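# The compressible Euler limit for DiPerna–Lions solutions of the hard-sphere Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that DiPerna–Lions solutions of the three-dimensional periodic hard-sphere Boltzmann equation converge to any given smooth solution of the full compressible Euler system, on any compact interval of smoothness. The only hypothesis is that the initial relative entropy is bounded by a fixed power of the Knudsen number. No pointwise bound, higher moment or regularity is assumed, either on the data or on the kinetic solutions. The proof is a weak–strong stability estimate with only polynomial loss in the Knudsen number.

## 1. Introduction

### Setting

Write $D=\partial_t+v\cdot\nabla_x$ and $\langle v\rangle=(1+|v|^2)^{1/2}$. On $[0,T]\times\mathbb T^3\times\mathbb R^3$ consider
$$\varepsilon Df=Q(f,f)=Q^+(f,f)-f\,\nu(f),\tag{1}$$
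$$Q^+(\varphi,\psi)=\iint|v-v_*|\,\varphi'\psi'_*\,d\sigma\,dv_*,\qquad \nu(\varphi)=\int|v-v_*|\,\varphi_*\,dv_* .$$
Here $v',v'_*=\frac12(v+v_*\pm|v-v_*|\sigma)$, and $d\sigma$ is the uniform probability on $S^2$. We write $Q(\varphi,\psi)$ for the symmetric polarization of $Q$. The measure $d\Xi=|v-v_*|\,d\sigma\,dv_*\,dv$ is invariant under $v\leftrightarrow v_*$, under $v'\leftrightarrow v'_*$, and under $(v,v_*)\leftrightarrow(v',v'_*)$. Put
$$P=ff_*,\qquad P'=f'f'_*,\qquad \xi=(1,v),\qquad H(f|g)=\iint\Big(f\log\frac fg-f+g\Big)dv\,dx .$$

A **DiPerna–Lions solution** is a function $f\ge0$, weakly continuous in time with values in $L^1$, with $f(0)=f_0$ and $\sup_t\iint f(\langle v\rangle^2+|\log f|)<\infty$, which has the following properties.

* **(S1)** It is a renormalized solution of (1). We use the equivalent mild form: $f$ is absolutely continuous and satisfies (1) along almost every characteristic.
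* **(S2)** There are positive semidefinite $3\times3$ matrix measures $\Sigma_t$ on $\mathbb T^3$ such that $\int\xi\otimes\xi\,f\,dv+\operatorname{diag}(0,\Sigma_t)$ is divergence free in $(t,x)$.
* **(S3)** With $|\Sigma_t|=\operatorname{tr}\Sigma_t(\mathbb T^3)$, for almost every $t$,
$$\iint|v|^2f(t)+|\Sigma_t|\le\iint|v|^2f_0,$$
$$\iint f\log f\,(t)+\frac1{4\varepsilon}\int_0^t\!\!\iint(P'-P)\log\frac{P'}P\,d\Xi\,dx\,ds\le\iint f_0\log f_0 .$$

Such solutions exist globally for every datum of finite mass, energy and entropy, by DiPerna–Lions [DL] and Lions–Masmoudi [LM]. See also [Go] and [Se, §3.4.1].

Let $(\rho,u,\theta)$, with $\rho,\theta>0$, be a $C^\infty$ solution on $[0,T]\times\mathbb T^3$ of the Euler system
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho(\partial_t+u\cdot\nabla)u+\nabla(\rho\theta)=0,\qquad(\partial_t+u\cdot\nabla)\theta+\tfrac23\theta\operatorname{div}u=0 .$$
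Let $M=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$ and $M_0=M|_{t=0}$.

### Previous results

For *strong* solutions, the limit $f\to M$ is due to Nishida [Ni] and Caflisch [Ca]. Initial layers were treated by Ukai–Asano [UA] and Lachowicz [La], and Guo–Jang–Jiang [GJJ] developed an $L^2$–$L^\infty$ theory. These results require weighted pointwise or Sobolev bounds on the data. Recent work also reaches Riemann solutions with shocks [CKK]. Lions' weak–strong uniqueness theorem [Li] transfers such results to weak solutions only when these have the same regular data.

For *DiPerna–Lions* solutions, the program of Bardos–Golse–Levermore [BGL] has produced the incompressible Navier–Stokes limit [GS], the incompressible Euler limit [SR1], and the acoustic limit for amplitudes $O(\sqrt\varepsilon)$ [JLM]. All of these concern vanishing fluctuations about a constant state.

The compressible Euler limit of these solutions is a long-standing open problem; see [SR2, Chapter 6] and the survey [Go]. The derivative of $H(f|M)$ contains the cubic moment $\int f\,|v|^2v\cdot\nabla\theta^{-1}$, which entropy does not control, and local conservation of energy is unknown. To my knowledge, no convergence theorem was known under any hypothesis allowing all data in an entropy neighborhood of $M_0$ of polynomial size in $\varepsilon$.

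### New results

**Theorem 1.** Let $(\rho,u,\theta)$ be as above and let $C_0>0$. There are $C,\varepsilon_0>0$ such that, for $\varepsilon<\varepsilon_0$, every DiPerna–Lions solution with
$$H(f_0|M_0)\le C_0\,\varepsilon^{1800}$$
satisfies
$$\sup_{t\le T}\Big(\iint\langle v\rangle^2|f-M|\,dv\,dx+H(f(t)|M(t))\Big)\le C\varepsilon,\qquad \operatorname*{ess\,sup}_{t\le T}|\Sigma_t|\le C\varepsilon^{1800}.$$

In particular, the mass, momentum and energy densities converge in $L^\infty_tL^1_x$. There is no restriction on the size of the Euler solution or on its temperature ratio.

One may take $f_0=(1-\varepsilon^{1800})M_0+\varepsilon^{1800}\varphi$ for *any* $\varphi\ge0$ of finite mass, energy and entropy. Thus $f_0$ may lie in no $L^p$ with $p>1$ and may have infinite third moment. Nonuniqueness of DiPerna–Lions solutions has recently been announced [OA]; Theorem 1 applies to every solution with the given datum.

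The exponent $1800$ is not optimized, but the proof does need a polynomial rate. I do not decide whether $H(f_0|M_0)\to0$ alone suffices.

Theorem 1 follows from a stability theorem.

**Theorem 2.** Let $N\ge1800$. Let $g=g^\varepsilon$ be measurable and $C^1$ in $(t,x)$, with $g(0)\ge0$. Put $\mathcal R=\varepsilon Dg-Q(g,g)$ and assume
$$|g-M|\le C_0\varepsilon\langle v\rangle^{-3}M^{1/2},\qquad\|\mathcal R\|_{L^1_{t,x,v}}\le C_0\varepsilon^N.\tag{2}$$
Then, for small $\varepsilon$, every DiPerna–Lions solution with $H(f_0|g(0))\le C_0\varepsilon^N$ satisfies
$$\sup_{t\le T}\iint\langle v\rangle^2|f-g|\le C\varepsilon^{(N-3)/2},\qquad \operatorname*{ess\,sup}_{t\le T}|\Sigma_t|\le C\varepsilon^N .$$

Section 8 constructs such a $g$ for every $N$. Theorem 2 therefore also justifies the Hilbert expansion, to any order, for sufficiently well-prepared weak solutions.

### Method

We take the general idea of seeking convergence through a weak–strong principle from Feireisl and Lukáčová-Medvid'ová [FL], building on [FGSW]. They prove convergence of a numerical scheme where compactness is unavailable. Concentration defects are kept in the equations, dominated by the defect in the energy inequality, and eliminated by comparison with a smooth solution. Defects are absorbed similarly in [LM].

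In our proof, the whole part of $f$ above a fixed global Maxwellian $m$, together with $\Sigma$, resembles such a defect. Since $Dm=0$, its entropy inequality contains no cubic moment (Section 3). The price is a collision term of the wrong sign and of size $1/\varepsilon$.

The main new estimate (Section 4) shows that this term is harmless unless $f-g$ is appreciable on a non-negligible set of velocities. In that case a positive tensor built from $f-g$ is nondegenerate, and Serre's compensated integrability [Se] bounds the error *superlinearly* (Section 6). The bounded part of $f$ is handled by a weighted $L^2$ estimate (Section 5). Its weight is in the spirit of the two-Maxwellian splitting of [Ca] and the weights of [JSWZZ].

## 2. Notation and elementary bounds

Sections 2–7 prove Theorem 2. Constants $c,C$ may depend on $M,T,C_0,N$, but not on $f$ or $\varepsilon$. We take $\varepsilon$ small, set
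$$R=\varepsilon^{-5},$$
and write $\omega$ for quantities bounded by $Ce^{-c/\varepsilon}$. Balls $B_\ell$ are centered at $v=0$.

Fix $m=Ke^{-\beta|v|^2}$, with $\beta>0$ small and $K$ large, such that
$$M^{1/2}\le m,\qquad \gamma:=M/m\le\tfrac18e^{-\beta|v|^2}.$$
Then $|g-M|\le C_0\varepsilon m$ and $|g|\le m/4$. Both $\nu(M)$ and $\nu(m)$ are comparable to $\langle v\rangle$. Fix $\kappa\in(0,\frac14]$ with $44\kappa\,\nu(m)\le\nu(M)$.

Define
$$\tilde f=\max(f,m),\qquad F=\min(f,2m),\qquad r=F-g,\qquad \mu=M+\varepsilon m\le m,$$
$$\Phi=\Big(f\log\frac fm-f+m\Big)1_{f>m},\qquad W(t)=\iint\Phi,\qquad Z(t)=\iint\frac{r^2}\mu .$$
Note that $|r|\le\min(3m,|f-g|)$.

At each $(t,x)$ consider the velocity sets
$$O=\{f\ge2m\},\qquad U=\{|f-M|>\kappa m\},\qquad V=\{|f-g|>m/R\}\cup B_{3R}^c .$$
Both $U$ and $V$ contain $\{f>m\}$. For a velocity set $S$, put $n_S=\int_S\langle v\rangle^2\tilde f\,dv$. Then
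$$\int n_O\,dx\le \frac C\varepsilon W+\omega,\qquad\int n_U\,dx\le\frac C\varepsilon(W+Z)+\omega,\qquad\int n_V\,dx\le\frac{CR^2}\varepsilon(W+Z)+\omega.\tag{3}$$

To see this, first let $|v|>\varepsilon^{-1/2}$. Either $\tilde f\le me^{\beta|v|^2/2}$, which contributes $\omega$, or $\Phi\ge c\langle v\rangle^2f$. For $|v|\le\varepsilon^{-1/2}$ we have $\langle v\rangle^2\le2/\varepsilon$. There we use $f\le C\Phi$ on $O$, and $\tilde f\le2s^{-2}r^2/m$ on $\{|f-g|>sm\}\setminus O$, with $s=\kappa/2$ or $s=1/R$.

Next define
$$e=\begin{cases}(|f-g|-m/R)_+&\text{on }B_{3R},\\ f&\text{on }B_{3R}^c,\end{cases}\qquad \lambda(t,x)=\inf\{s\ge0:\ |B_{3R}\cap\{e>s\}|\le R^{-18}\},$$
$$J(t)=\int_0^t\!\!\int\lambda^{4/3}\,dx\,ds .$$
Thus
$$|B_{3R}\cap\{e>\lambda\}|\le R^{-18}\le|B_{3R}\cap\{e\ge\lambda\}|.\tag{4}$$
On $U\cap B_{3R}$ we have $e\ge|f-M|/2$ and $\tilde f\le(1+1/\kappa)|f-M|$. Hence
$$k:=\tilde f\,1_U\le C_1e\quad\text{on }B_{3R}.\tag{5}$$

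Finally, put $X=\tilde f\tilde f_*$, $X'=\tilde f'\tilde f'_*$, and
$$\mathcal G=\int(P-P')_+\log^+\frac X{X'}\,d\Xi,\qquad\mathcal B=\int(P'-P)_+\log^+\frac X{X'}\,d\Xi .$$
If $P'>2X$, then $P'>2P$ and $X'>2X$. Consequently
$$P+P'\le3X+C(P'-P)_+\log^+(X'/X),\tag{6}$$
and the last term has $d\Xi$-integral $C\mathcal G$.

## 3. The entropy of the excess

**Lemma 3.** The functions $\mathcal G$ and $\mathcal B$ are integrable in $(t,x)$, and for almost every $t$,
$$W(t)+\beta|\Sigma_t|+\frac1{2\varepsilon}\int_0^t\!\!\int(\mathcal G-\mathcal B)\le W(0).$$

*Proof.* Conservation of mass and (S3) give
$$H(f(t)|m)+\beta|\Sigma_t|+\frac1{4\varepsilon}\int_0^t\!\!\iint(P'-P)\log\frac{P'}P\le H(f_0|m).\tag{7}$$
Since $P'\le2P+C(P'-P)\log(P'/P)$, the function $(P+P')1_{f\le2m}$ is integrable for $d\Xi\,dx\,dt$.

Let $b_j=\max(\min(f/m,1),1/j)$ and
$$\Psi_j=-\int_{\min(f,m)}^m\log\max(s/m,1/j)\,ds\in[0,m].$$
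By (S1), $\varepsilon D\Psi_j=Q(f,f)\log b_j$. The integrability just noted allows us to integrate and symmetrize this identity. Subtracting the result from (7) gives
$$\Big[H(f|m)-\iint\Psi_j\Big]_0^t+\beta|\Sigma_t|+\frac1{4\varepsilon}\int_0^t\!\!\iint(P'-P)\log\frac{X_j'}{X_j}\le0,\qquad X_j=\frac P{b_jb_{j*}}.$$
The integrand is zero where $P=P'=0$. By (7), the set where exactly one of $P,P'$ vanishes is null. Elsewhere $P\le X_j\uparrow X$, and likewise for the primed quantities.

Suppose the integrand is negative, say $P'>P$ and $X_j'<X_j$. Its modulus is then at most $X_j'\log(X_j/X_j')\le X$. Also $P<X$, so $f<m$ or $f_*<m_*$, and therefore $X\le\tilde fm_*+m\tilde f_*$. This bound is integrable and independent of $j$. The same argument shows that $\mathcal B$ is integrable.

Fatou's lemma now applies. The bracket tends to $W(t)-W(0)$, and
$$\tfrac14\int(P'-P)\log(X'/X)\,d\Xi=\tfrac12(\mathcal G-\mathcal B).\qquad\square$$

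## 4. The collision inequality

**Lemma 4.** At almost every $(t,x)$,
$$2\mathcal B\le\mathcal G+CR^{-1}n_U+CR^{33}\lambda^{4/3}.$$

*Proof.* We use three elementary facts. First, for $y,z>0$,
$$z\log^+(y/z)\le(y-z)_+\le y\log^+(y/z),\qquad z\log^+(y/z)\le\min(y,\sqrt{yz}).\tag{8}$$
Second,
$$\int km_*\,1_{\{|v|>R\text{ or }|v_*|>R\}}\,d\Xi\le Cn_U/R.\tag{9}$$
Third, for every $v$ and every measurable set $S$,
$$\iint_{|v-v_*|\le3R}|v-v_*|\big(1_S(v')+1_S(v'_*)\big)\,d\sigma\,dv_*\le CR^2|S|^{2/3}.\tag{10}$$
Indeed, Carleman's representation reads
$$\iint|v-v_*|\,\psi(v',v'_*)\,d\sigma\,dv_*=\frac1\pi\int\frac{dy}{|y|}\int_{z\perp y}\psi(v+y,v+z)\,dz,$$
with $v_*-v=y+z$. In (10) we have $|z|\le3R$, and $\int_{S-v}|y|^{-1}dy\le C|S|^{2/3}$.

**Case 1: $\lambda\le R^{-6}$.** By (4) and (5), the set $E=B_{3R}\cap\{k>C_1R^{-6}\}$ has measure at most $R^{-18}$. Since $k\ge m$ on $U$,
$$|U\cap B_\ell|\le R^{-18}\quad\text{for each fixed }\ell\text{ and all large }R.\tag{11}$$

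Write
$$a=\tilde f/m,\qquad b=\min(f/m,1),\qquad h=(f-m)_+=m(a-1),\qquad A=aa_*,\qquad p=bb_* .$$
Then $P=mm_*pA$ and $X=mm_*A$. The integrand of $2\mathcal B-\mathcal G$ is supported in $\{A>A'\}$. There it is at most $mm_*(2p'A'-pA)\log(A/A')$.

If $a,a_*>1$, then $p=1$, so $P>P'$ and the integrand is nonpositive. By symmetry and (8), it follows that
$$\mathcal B-\tfrac12\mathcal G\le\int_{a>1}mm_*\Big[2p'A'\log^+\frac a{A'}-b_*1_{U^c}(v_*)\,(a-A')_+\Big]d\Xi .$$

Let $\mathcal C=\{v'\in U,\ v'_*\in U\}$. Outside $\mathcal C$, one of $a',a'_*$ equals $1$. So, for $a>1$,
$$A'\log^+(a/A')\le a-1,\qquad(a-A')_+\ge(a-1)-(a'-1)-(a'_*-1).$$
On $\mathcal C$ we use instead
$$A'\log^+(a/A')\le\min(a,\sqrt{aA'}),\qquad(a-A')_+\ge(a-1)-\min(a,\sqrt{aA'}).$$
Since $b\le\gamma+\kappa$ outside $U$, the symmetries of $d\Xi$ give
$$\mathcal B-\tfrac12\mathcal G\le-\int h\,\nu(f1_{U^c})\,dv+I_1+I_2+3I_3,$$
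where
$$I_1=4\int hm_*(\gamma'+\kappa)\,b'_*\,d\Xi,$$
$$I_2=\int mm_*1_U(v)(\gamma_*+\kappa)(a'+a'_*-2)\,d\Xi=2\int hm_*(\gamma'+\kappa)1_U(v'_*)\,d\Xi,$$
$$I_3=\int\min\Big(km_*,\sqrt{km_*k'k'_*}\Big)\,d\Xi .$$

Using $b\le\min(1,\gamma+\kappa+1_U)$, we get
$$I_1+I_2\le\int hm_*\big[4\gamma'\gamma'_*+10\kappa+6\gamma'1_U(v'_*)\big]d\Xi .$$
Now $m_*\gamma'\gamma'_*=\gamma M_*\le M_*/8$, and $\nu(f1_{U^c})\ge\nu(M)-\kappa\nu(m)-\nu(M1_U)$. By the choice of $\kappa$,
$$\mathcal B-\tfrac12\mathcal G\le\int h\Big[-\tfrac14\nu(M)+\nu(M1_U)+6j_U\Big]dv+3I_3,\tag{12}$$
where
$$j_U(v)=\iint|v-v_*|\,m_*\gamma'\,1_U(v'_*)\,d\sigma\,dv_* .$$

We claim that the bracket in (12) is negative for large $R$. By (11), $\nu(M1_U)=o(1)\langle v\rangle$ as $R\to\infty$. The mean of $e^{-\beta|\cdot|^2}$ over any sphere of radius $s$ is at most $C\min(1,s^{-2})$, so $j_U\le C$. This proves the claim outside a fixed ball in $v$. On that ball, $j_U\to0$ uniformly: cut off the Gaussian tail in $v_*$, and then use (11) and estimate (10) with a fixed radius in place of $R$.

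It remains to bound $I_3$. By (9) and (10), the collisions with $v$ or $v_*$ outside $B_R$, or with $v'$ or $v'_*$ in $E$, contribute at most $Cn_U/R$. Put $k_1=k1_{B_{3R}\setminus E}$, so that $\int k_1\le CR^{-3}$. By Cauchy–Schwarz, the other collisions contribute at most
$$\Big(\int km_*\,d\Xi\Big)^{1/2}\Big(\int k_1k_{1*}\,d\Xi\Big)^{1/2}\le Cn_U^{1/2}\int\langle v\rangle k_1\le Cn_U\Big(\int k_1\Big)^{1/2}\le \frac{Cn_U}R .$$

**Case 2: $\lambda>R^{-6}$.** On the support of the integrand of $\mathcal B$ we have $P<P'\le X'<X$ and $X'\ge mm_*$. So one of $f/m$ and $f_*/m_*$ is above $1$, and the other is below $1$. By symmetry and (8),
$$\mathcal B\le2\int\min\big(km_*,\sqrt{km_*X'}\big)\,d\Xi.\tag{13}$$
By (9), we may restrict this integral to $v,v_*\in B_R$.

Set $\Lambda=R^{21}\lambda$. Then $\Lambda^{2/3}>R^{10}>K$ and $R^5\Lambda^{4/3}=R^{33}\lambda^{4/3}$. Define
$$S_1=B_{2R}\cap\{\tilde f>\Lambda^{2/3}\},\qquad S_2=B_{3R}\cap\{\tilde f>\Lambda\}.$$
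By (4) and (5), $|S_2|\le R^{-18}$.

*Suppose $|S_1|\le R^{-6}$.* By (10), the collisions with $v'$ or $v'_*$ in $S_1$ contribute at most $Cn_U/R$ to (13). For the others $X'\le\Lambda^{4/3}$, so
$$\sqrt{km_*X'}\le\sqrt{m_*}\,\big(k/R+R\Lambda^{4/3}\big).$$
Their contribution is at most $Cn_U/R+CR^5\Lambda^{4/3}$, as required.

*Suppose $|S_1|>R^{-6}$.* Let $S_3=B_R\cap\{k>2\Lambda^{4/3}\}$. Bounding the minimum in (13) by $km_*$ gives
$$\mathcal B\le Cn_U/R+CR^4\Lambda^{4/3}+CR\int_{S_3}f\,dv.\tag{14}$$
Take $v\in S_3$ and $v_*\in S_1$. Then $v',v'_*\in B_{3R}$ and $P=X>2\Lambda^2$. If $v',v'_*\notin S_2$, then $P'\le X'\le\Lambda^2$, so the integrand of $\mathcal G$ is at least $cf\Lambda^{2/3}$.

For fixed $v$, by (10), the measure of these pairs $(v_*,\sigma)$ with respect to $|v-v_*|\,d\sigma\,dv_*$ is at least
$$c|S_1|^{4/3}-CR^2|S_2|^{2/3}\ge cR^{-8}-CR^{-10}\ge c'R^{-8}.$$
Hence $\mathcal G\ge cR^2\int_{S_3}f$. For large $R$, the last term of (14) is therefore at most $\mathcal G/2$. $\square$

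## 5. The bounded part

**Lemma 5.** For almost every $t$,
$$Z(t)\le Z(0)+C\int_0^tZ+\frac C{\varepsilon^2}\Big(\int_0^t\!\!\int(n_O+\mathcal G)+\|\mathcal R\|_{L^1}+R^8J(t)\Big).$$

*Proof.* **Step 1: the equation.** By (S1),
$$\varepsilon DF=Q(f,f)1_{O^c}=:Q(F,F)+\mathcal E .$$
We claim that
$$\int|\mathcal E|\,dv\le C(n_O+\mathcal G).\tag{15}$$
On $O$ we have $|\mathcal E|=|Q(F,F)|\le C\langle v\rangle m$. For $v\notin O$, only collisions with one of $v_*,v',v'_*$ in $O$ contribute to $\mathcal E$, and their integrand is bounded by $P+P'$. Apply (6), together with $X\le4mm_*+2m(f1_O)_*$ and $mm_*=m'm'_*$. This proves (15).

With $L=-2Q(M,\cdot)$, we obtain
$$\varepsilon Dr+Lr=2Q(g-M,r)+Q(r,r)+\mathcal E-\mathcal R.\tag{16}$$

**Step 2: norms.** Fix $(t,x)$. For a weight $w>0$ write
$$(\varphi,\psi)_w=\int\frac{\varphi\psi}w\,dv,\qquad\|\varphi\|_w^2=(\varphi,\varphi)_w,\qquad[\varphi]_w=\|\langle v\rangle^{1/2}\varphi\|_w .$$
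For $w\in\{M,m\}$, Cauchy–Schwarz and $ww_*=w'w'_*$ give
$$\|\langle v\rangle^{-1/2}Q(\varphi,\psi)\|_w\le C\big(\|\varphi\|_w[\psi]_w+[\varphi]_w\|\psi\|_w\big).\tag{17}$$
Pointwise minimization shows that
$$\|\varphi\|_\mu^2=\min_{\varphi=\varphi_1+\varphi_2}\big(\|\varphi_1\|_M^2+\varepsilon^{-1}\|\varphi_2\|_m^2\big).$$
Hence *a bound on the norm of a linear operator that holds for both $\|\cdot\|_M$ and $\|\cdot\|_m$ also holds for $\|\cdot\|_\mu$.* By (2), $[g-M]_m\le[g-M]_M\le C\varepsilon$. So (17) implies
$$|(L\varphi,\psi)_\mu|\le C[\varphi]_\mu[\psi]_\mu,\qquad|(Q(g-M,r),r)_\mu|\le C\varepsilon[r]_\mu^2.\tag{18}$$

Let $\Pi r=Mq$, with $q\in\operatorname{span}(1,v,|v|^2)$, have the same mass, momentum and energy as $r$. Put $r^\perp=r-\Pi r$. The coefficients of $q$ are bounded by $C\|r\|_m\le C\|r\|_\mu$. In particular,
$$[r]_\mu\le[r^\perp]_\mu+C\|r\|_\mu .$$

**Step 3: coercivity.** We prove
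$$(Lr,r)_\mu\ge c[r^\perp]_\mu^2-C\varepsilon\|r\|_\mu^2.\tag{19}$$
We use two classical facts about hard spheres [Gr; CIP, Chapter 7]:

* the spectral gap estimate $(L\varphi,\varphi)_M\ge c[\varphi^\perp]_M^2$;
* for any Maxwellian $w$, the operator $\varphi\mapsto2Q^+(w,\varphi)+w\,\nu(\varphi)$ is compact for $\|\cdot\|_w$.

Write $L=\nu(M)-\mathcal K$ and $\chi=1_{B_\ell}$. The compact positive operator above dominates $\mathcal K$ both for $w=M$ and for $w=m$. Thus $\mathcal K-\chi\mathcal K\chi$ has norm $o_\ell(1)$ as $\ell\to\infty$ in both spaces, and hence for $\|\cdot\|_\mu$. This is uniform in $\varepsilon$. By rescaling to the standard Maxwellian, it is also uniform in $(t,x)$.

On $B_\ell$ we have $M/\mu=1+O_\ell(\varepsilon)$. So, for $\varphi=r^\perp$,
$$(L\varphi,\varphi)_\mu\ge(L\chi\varphi,\chi\varphi)_M+c[(1-\chi)\varphi]_\mu^2-\big(o_\ell(1)+O_\ell(\varepsilon)\big)\|\varphi\|_\mu^2 .$$
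Since $\Pi\chi\varphi=-\Pi(1-\chi)\varphi$, we have $[\Pi\chi\varphi]_M\le o_\ell(1)\|\varphi\|_\mu$. Apply the spectral gap, fix $\ell$ large, and then take $\varepsilon$ small. This gives $(Lr^\perp,r^\perp)_\mu\ge c[r^\perp]_\mu^2$.

Next, $Lr=Lr^\perp$ and $\int q\,Lr^\perp\,dv=0$. Using (18) and $\mu\ge\varepsilon m$,
$$|(Lr,\Pi r)_\mu|=|(Lr^\perp,\varepsilon mq)_\mu|\le C\sqrt\varepsilon\,[r^\perp]_\mu\|r\|_\mu .$$
Young's inequality yields (19).

**Step 4: transport of the weight.** We have $|D\mu|\le C\langle v\rangle^3M$ and
$$\langle v\rangle^3M/\mu\le\langle v\rangle^3(\gamma/\varepsilon)^{1/2}\le C\varepsilon^{-1/2}.$$
Splitting $r=r^\perp+Mq$ gives
$$\varepsilon\int r^2|D\mu^{-1}|\,dv\le C\sqrt\varepsilon\,\|r^\perp\|_\mu^2+C\varepsilon\|r\|_\mu^2.\tag{20}$$

**Step 5: the cubic term.** By (17) and $\mu\ge\varepsilon m$,
$$|(Q(r,r),r)_\mu|\le C\varepsilon^{-1}\|r\|_m[r]_m^2 .$$
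Everywhere $r^2/m\le9m$, and on $B_{3R}$ also $r^2/m\le4m/R^2+6e$. If $\lambda\le R^{-6}$, these bounds and (4) give $\|r\|_m\le C/R$. Otherwise $\|r\|_m[r]_m^2\le C\le CR^8\lambda^{4/3}$. In both cases,
$$|(Q(r,r),r)_\mu|\le C\varepsilon[r]_\mu^2+C\varepsilon^{-1}R^8\lambda^{4/3}.\tag{21}$$

**Step 6: conclusion.** Multiply (16) by $r/\mu$ and integrate along characteristics. This is legitimate because $|r|/\mu\le3/\varepsilon$ and every term of (16) is integrable. The terms in (18), (20) and (21) involving $r^\perp$ are absorbed by (19). Therefore
$$\frac\varepsilon2Z'\le C\varepsilon Z+\frac C\varepsilon\int\Big(R^8\lambda^{4/3}+\int(|\mathcal E|+|\mathcal R|)\,dv\Big)dx .$$
Now use (15). $\square$

## 6. The superlinear estimate

We use Serre's inequality [Se, Theorem 2.3] in the following form. If $\mathbb A$ is a smooth, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\mathbb R^4$, then
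$$\int(\det\mathbb A)^{1/3}\le C\|\operatorname{Div}\mathbb A\|_{L^1}^{4/3}.\tag{22}$$

**Lemma 6.** For every $t\in(0,T]$,
$$J(t)\le CR^{80}\Big[\frac R\varepsilon\Big(\operatorname*{ess\,sup}_{s\le t}\Big(\int n_V\,dx+|\Sigma_s|\Big)+\int_0^t\!\!\int\mathcal G+\|\mathcal R\|_{L^1}\Big)\Big]^{4/3}.$$
In particular, $J$ is finite and continuous.

*Proof.* Set
$$\mathbb A_0=\int\xi\otimes\xi\,e\,dv,\qquad\mathbb A=\mathbb A_0+\operatorname{diag}(0,\Sigma).$$
Since $e\le2\tilde f1_V$, the mass of $\mathbb A$ at time $s$ is at most $C(\int n_V\,dx+|\Sigma_s|)$.

*The determinant.* For a unit vector $z\in\mathbb R^4$ and $0<d<1/2$,
$$|B_{3R}\cap\{|z\cdot\xi|\le d\}|\le CR^3d .$$
Indeed, this set is empty unless the velocity part of $z$ has length at least $c/R$, and then it lies in a slab of width $CRd$. Take $d=cR^{-21}$ with $c$ small. By (4), we have $e\ge\lambda$ and $|z\cdot\xi|>d$ on a set of measure at least $R^{-18}/2$. Hence $\mathbb A_0\ge cR^{-60}\lambda\,\mathrm{Id}$, and
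$$\lambda^{4/3}\le CR^{80}(\det\mathbb A_0)^{1/3}.\tag{23}$$

*The divergence.* The function $e-f$ is bounded and supported in $B_{3R}$. Put $\eta=\operatorname{sign}(f-g)1_V$ on $B_{3R}$ and $\eta=1$ elsewhere. Then $\eta=0$ outside $V$, and $\eta=1$ where $f>m$. The chain rule along characteristics gives
$$\varepsilon D(e-f)=(\eta-1)Q(f,f)-\eta1_{B_{3R}}\big(Q(g,g)+\mathcal R\big).$$
The right side is integrable, because its first term is supported in $\{f\le m\}$. By (S2),
$$\operatorname{Div}\mathbb A=\int\xi\,D(e-f)\,dv .$$

We claim that
$$\Big|\int\xi\,(\eta-1)Q(f,f)\,dv\Big|\le CR(n_V+\mathcal G).\tag{24}$$
Note that $\tilde f\le m+\tilde f1_V$.

If $n_V\ge1$, then (6) bounds the left side of (24) by
$$CR\Big(\int m\tilde f_*\,d\Xi+\mathcal G\Big)\le CR(1+n_V+\mathcal G),$$
which suffices.

If $n_V<1$, we use $\int\xi\,Q(f,f)\,dv=0$. This integral converges absolutely, since $f(t,x,\cdot)$ has a finite second moment. The left side of (24) is then at most $\int1_V(v)\langle v\rangle(P+P')\,d\Xi$. Insert $f\le m+\tilde f1_V$ and expand. The terms $mm_*=m'm'_*$ contribute at most $Cn_V$, because $v\in V$. The others contribute at most $C(n_V+n_V^2)$, because
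$$\langle v\rangle|v-v_*|\le C\min\big(\langle v\rangle^2\langle v_*\rangle^2,\ \langle v'\rangle^2\langle v'_*\rangle^2\big).$$
This proves (24).

Since $|Q(g,g)|\le C\langle v\rangle m$, we conclude that
$$|\operatorname{Div}\mathbb A|\le\frac{CR}\varepsilon\Big(n_V+\mathcal G+\int|\mathcal R|\,dv\Big).$$

*Conclusion.* Extend $\mathbb A$ periodically and multiply it by $\phi(s)\psi(x)$. Here $\psi\in C_c^\infty(\mathbb R^3)$ is nonnegative and equals $1$ on a period cell, while $\phi\in C_c^\infty(0,t)$ satisfies $0\le\phi\le1$ and $\int|\phi'|\le2$. The derivatives of these cutoffs add to the divergence a measure of mass at most $C\operatorname{ess\,sup}_{s\le t}(\int n_V\,dx+|\Sigma_s|)$.

Mollify and apply (22). The determinant is monotone on positive semidefinite matrices, so $\Sigma$ may be dropped on the left. Remove the mollification by Fatou's lemma, let $\phi\uparrow1$, and use (23). $\square$

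## 7. Proof of Theorem 2

Since $0\le g(0)\le m$, we have $W(0)\le H(f_0|g(0))$. At $t=0$ we also have $r^2/m\le C(\sqrt{f_0}-\sqrt{g(0)})^2$, so $Z(0)\le C\varepsilon^{-1}H(f_0|g(0))$.

Define
$$Y(t)=W(t)+\beta|\Sigma_t|+\varepsilon^3Z(t)+\frac1{8\varepsilon}\int_0^t\!\!\int\mathcal G,\qquad\Theta(t)=\varepsilon^{-1}R^{33}J(t)=\varepsilon^{-166}J(t).$$
For fixed $\varepsilon$, the function $Y$ is essentially bounded.

Lemmas 3 and 4, together with (3) and $R=\varepsilon^{-5}$, give
$$W(t)+\beta|\Sigma_t|+\frac1{4\varepsilon}\int_0^t\!\!\int\mathcal G\le C\varepsilon^N+C\varepsilon^3\int_0^t(W+Z)+C\Theta(t).$$
Lemma 5 and (3) give
$$\varepsilon^3Z(t)\le C\varepsilon^N+C\int_0^t(W+\varepsilon^3Z)+C\varepsilon\int_0^t\!\!\int\mathcal G+C\Theta(t).$$
Add these inequalities and absorb the term $C\varepsilon\iint\mathcal G$. Since $\Theta$ is nondecreasing, Gronwall's lemma yields
$$\operatorname*{ess\,sup}_{s\le t}Y(s)\le C\big(\varepsilon^N+\Theta(t)\big).\tag{25}$$

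By (3), $\int n_V\,dx\le C\varepsilon^{-14}Y+\omega$. Lemma 6 and (25) therefore give
$$\Theta(t)\le C\varepsilon^{-166-400}\big[\varepsilon^{-20}(\varepsilon^N+\Theta(t))\big]^{4/3}\le C\varepsilon^{-593}\big(\varepsilon^N+\Theta(t)\big)^{4/3}.$$
The function $\Theta$ is continuous and $\Theta(0)=0$. If $\Theta(t)=\varepsilon^N$ for some $t$, then
$$1\le C\varepsilon^{N/3-593}\le C\varepsilon^7,$$
which is false for small $\varepsilon$. Thus $\Theta<\varepsilon^N$ on $[0,T]$, and $Y\le C\varepsilon^N$ almost everywhere. This gives the bound on $\Sigma$.

Finally, $|f-g|\le|r|+f1_O$. By Cauchy–Schwarz and (3),
$$\iint\langle v\rangle^2|f-g|\le CZ^{1/2}+C\varepsilon^{-1}W+\omega\le C\varepsilon^{(N-3)/2}$$
for almost every $t$. Weak continuity of $f$ and lower semicontinuity extend this to every $t$. $\square$

## 8. Consistency and the proof of Theorem 1

**Proposition 7.** For every integer $N\ge1$ there is a family $g^\varepsilon$ with $g^\varepsilon(0)=M_0$ that satisfies (2) for some $C_0$ and all small $\varepsilon$.

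This is the classical Hilbert expansion with initial layer [Gr, Ca, La]. We recall the construction in order to check (2).

*Proof.* Let $\mathcal S$ be the space of measurable functions $\varphi(v)$ with $\sup\langle v\rangle^j|\varphi|<\infty$ for all $j$. The map
$$(\varphi,\psi)\mapsto M^{-1/2}Q(M^{1/2}\varphi,M^{1/2}\psi)$$
is continuous on $\mathcal S$. It depends on $(\rho,u,\theta)$ only through a factor $M_*^{1/2}$ in the integrand, and hence smoothly.

On $M^{1/2}\mathcal S\cap\ker\Pi$, the semigroup $e^{-\tau L}$ decays exponentially in every seminorm, so $L$ is invertible there. This classical fact follows from the spectral gap, Duhamel's formula and Grad's bounds [Gr; CIP, Chapter 7]: the operator $M^{-1/2}\mathcal KM^{1/2}$ maps $L^2$ to $L^\infty$ and gains one power of $\langle v\rangle$ in weighted $L^\infty$. Derivatives in $(t,x)$ are estimated by differentiating the equations.

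Put $G_0=M$ and $\Gamma_0=0$. Let $L_0,\Pi_0$ denote $L,\Pi$ at $t=0$. For $j\ge1$ we construct $G_j(t,x,v)$ and $\Gamma_j(\tau,x,v)$ such that
$$LG_j=-DG_{j-1}+\sum_{i=1}^{j-1}Q(G_i,G_{j-i}),\qquad\Pi DG_j=0,\qquad G_j(0)+\Gamma_j(0)=0,$$
and $\partial_\tau\Gamma_j+L_0\Gamma_j=\mathcal F_j$, where
$$\mathcal F_j=-v\cdot\nabla_x\Gamma_{j-1}+\sum_{i=1}^{j-1}Q(\Gamma_i,\Gamma_{j-i})+2\sum_{\substack{i+l+s=j\\1\le s<j}}\frac{\tau^l}{l!}\,Q\big(\partial_t^lG_i(0),\Gamma_s\big).$$

The Euler system says precisely that $\Pi DG_0=0$. Given the terms of index less than $j$, proceed as follows.

1. The equation for $LG_j$ is solvable and determines $G_j^\perp$.
2. Set $\Pi_0\Gamma_j(\tau)=-\int_\tau^\infty\Pi_0\mathcal F_j$. Solve for $(1-\Pi_0)\Gamma_j$ with initial value $-G_j^\perp(0)$.
3. The condition $\Pi DG_j=0$ is the linearized Euler system for the moments of $G_j$, with a smooth source. It is linear and symmetrizable hyperbolic. Solve it on $[0,T]$ with $\Pi G_j(0)=-\Pi_0\Gamma_j(0)$.

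By induction, $M^{-1/2}G_j$ is smooth in $(t,x)$ with values in $\mathcal S$. Also $M_0^{-1/2}\Gamma_j$ and all its $x$-derivatives decay exponentially in $\mathcal S$ as $\tau\to\infty$. Define
$$g=M+1_{|v|\le\varepsilon^{-1/4}}\sum_{j=1}^N\varepsilon^j\big(G_j(t)+\Gamma_j(t/\varepsilon)\big).$$
Then $g(0)=M_0$.

Without the cutoff, the equations above and Taylor's formula for $G_i(\varepsilon\tau)$ give $\|\mathcal R\|_{L^1}=O(\varepsilon^{N+1})$. The cutoff commutes with $D$ and changes $\mathcal R$ by $O(e^{-c/\sqrt\varepsilon})$ in $L^1$.

On the support of the cutoff, $M_0\le M(t)e^{Ct/\sqrt\varepsilon}$. The decay $e^{-ct/\varepsilon}$ of the layers absorbs this factor. This gives the pointwise bound in (2). $\square$

*Proof of Theorem 1.* Apply Proposition 7 and Theorem 2 with $N=1800$. This gives the bound on $\Sigma$ and, by (2),
$$\sup_{t\le T}\iint\langle v\rangle^2|f-M|\le C\varepsilon .$$
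For the relative entropy, write
$$H(f|M)=\iint f\log f-\iint M\log M-\iint(f-M)(1+\log M).$$
The first term is at most its initial value, by (S3). The second is constant in time, because smooth Euler flows conserve entropy. The third is $O(\varepsilon)$, since $|\log M|\le C\langle v\rangle^2$. Hence $H(f(t)|M(t))\le H(f_0|M_0)+C\varepsilon$ for almost every $t$, and for every $t$ by lower semicontinuity. $\square$
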